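\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{definition}{Definition}
\newtheorem{propo}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\xr}{\mathbb{R}}
\newcommand{\xc}{\mathbb{C}}
\newcommand{\xq}{\mathbb{Q}}
\newcommand{\xg}{\mathfrak{g}}
\newcommand{\xsl}{\mathbf{SL}}
\newcommand{\xso}{\mathbf{SO}}
\newcommand{\xsu}{\mathbf{SU}}
\newcommand{\xhom}{\mathsf{Hom}}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Proper Affine Actions]{Proper Affine Actions of Surface Groups and Complex Hyperbolic Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

A complete affine manifold is the quotient of a finite dimensional real affine space by a group $\Gamma$ of affine transformations which acts freely and properly. Here \emph{properly} means that for each compact set $K$ only finitely many $\gamma\in\Gamma$ satisfy $\gamma K\cap K\ne\emptyset$. For a torsion free group, properness implies freeness. By a \emph{surface group} we mean the fundamental group of a closed orientable surface of genus at least $2$.

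Milnor \cite{Mi} asked whether such a group must be virtually polycyclic. Margulis \cite{Ma} answered with free groups acting on Minkowski space $\xr^{2+1}$. Mess \cite[Proposition 25]{Me} showed that no surface group acts properly by isometries of $\xr^{2+1}$. With the work of Fried and Goldman \cite{FG}, this shows that a finitely generated group acting properly on $\xr^3$ is virtually solvable or virtually free. Two questions arise. Which groups act properly on some affine space? And up to what dimension does the theorem of Mess hold?

Goldman and Margulis \cite{GMa} gave a second proof of Mess's theorem. It was extended to irreducible Fuchsian linear parts by Labourie \cite{La1}, and to Hitchin linear parts by Danciger and Zhang \cite{DZ} and Labourie \cite{La2}. In the other direction Danciger, Gu\'eritaud and Kassel \cite{DGK2} constructed proper affine actions of all right-angled Coxeter groups, and so of all virtually special groups. They also found surface groups acting properly on $\xr^6$. This left the dimensions $4$ and $5$. As far as we know, every word hyperbolic group previously known to act properly is virtually a subgroup of a right-angled Coxeter group.

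Our main result concerns the first question. In section~\ref{sec4} we show that \emph{for every $n\ge2$, every cocompact arithmetic lattice of the first type in $\xsu(n,1)$ acts properly on an affine space} (corollary~\ref{c1}). By a theorem of Py \cite{Py}, no finite index subgroup of such a lattice embeds in a Coxeter group, so these groups are out of reach of \cite{DGK2}. More generally, a cocompact arithmetic lattice in $\xso(n,1)_0$ or $\xsu(n,1)$ acts properly as soon as some finite index subgroup has nonzero first cohomology with coefficients in the standard representation (proposition~\ref{p3}). In the real case these are the classes which deform the flat spacetime $\{\text{light cone}\}/\Gamma$; compare the last paragraph of \cite{Me}.

We answer the second question completely. \emph{Every surface group acts properly on $\xr^5$, and none acts properly on $\xr^4$} (propositions~\ref{p2} and~\ref{p4}). In contrast with \cite{Me,La1}, the linear part of the action on $\xr^5$ is built from Fuchsian representations. It is an extension of the $2$-dimensional one by the Lorentzian one, over any prescribed hyperbolic structure.

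Both constructions have the same motivation. Behind Mess's theorem lies the fact that a first order deformation of a closed hyperbolic surface cannot shorten every geodesic. A deformation into a larger hyperbolic space can do so, to second order. Such a deformation is usually obstructed, and for complex hyperbolic lattices this is the rigidity theorem of Goldman and Millson \cite{GMi}. But to build an affine action we need only solve the part of the second order equation with values in the Lie algebra of the original group. For a surface this part is always solvable. For an arithmetic lattice we make it solvable by averaging over the commensurator.

Detecting properness by a quantity which is monotone along geodesics is an idea of \cite{GLM,DGK1}. Formula \eqref{eq3} below is similar in form to the second variation of length in \cite{Wo}. The signs in it are an infinitesimal case of the Schwarz lemma, used in a related way in \cite{DT}.

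We do not control the dimension of the affine space in proposition~\ref{p3}. The method does not treat nonuniform lattices, nor nonarithmetic lattices in $\xsu(n,1)$ for $n\ge2$. We claim nothing about compact quotients, which are the subject of Auslander's conjecture.

\section{Affine spaces of solutions}\label{sec2}

Let $G$ be $\xsl(2,\xr)$, $\xso(n,1)_0$ or $\xsu(n,1)$. Let $\xg$ be its Lie algebra, $H$ its symmetric space, and $\Gamma$ a torsion free cocompact lattice. For $v\in T_xH$ let $\tau_v\in\xg$ be the infinitesimal transvection with velocity $v$ at $x$. It depends linearly on $v$. The geodesic tangent to $v$ is $t\mapsto e^{t\tau_v}x$, so $\tau_v$ does not change when $v$ moves by the geodesic flow.

Each finite dimensional $G$-module $W$ carries Euclidean norms $|\ |_x$, $x\in H$, with $|gw|_{gx}=|w|_x$. A $W$-valued form $\theta$ on $H$ is \emph{equivariant} if $\gamma^*\theta=\gamma\cdot\theta$ for all $\gamma\in\Gamma$. The complex of equivariant forms computes $H^*(\Gamma,W)$.

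\begin{definition}\label{d1}
Let $E,W$ be $G$-modules. A \textnormal{system} is a triple $(a,b,c)$ of equivariant $1$-forms on $H$, with values in $E$, $\xhom(E,W)$ and $W$ respectively, such that
$$da=0,\qquad db=0,\qquad dc=b\wedge a.$$
Here $(b\wedge a)(u,v)=b(u)a(v)-b(v)a(u)$. A \textnormal{solution} of the system is a map $s=(w,Z):H\to E\oplus W$ with
$$dw=a,\qquad dZ=b(w)+c.$$
\end{definition}

\begin{propo}\label{p1}
The solutions of a system form an affine space $V$ of dimension $\dim E+\dim W$, on which $\Gamma$ acts affinely. Suppose that for each $C$ there is an $L$ with the following property: if $s\in V$, $|s(x)|_x\le C$ and $|s(y)|_y\le C$, then $d(x,y)\le L$. Then the action is proper.
\end{propo}

\begin{proof}
If $dw=a$, then $d(b(w)+c)=-b\wedge a+dc=0$. Since $H$ is simply connected, there is exactly one solution with a given value at a given point $x_0$. The equations are inhomogeneous linear, so $V$ is an affine space, and evaluation at $x_0$ is an affine isomorphism onto $E\oplus W$. The action is $(\gamma s)(x)=\gamma\cdot s(\gamma^{-1}x)$.

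Let $K\subset V$ be compact, and choose $C$ so that $|s(x_0)|_{x_0}\le C$ on $K$. If $s$ and $\gamma s$ both lie in $K$, then $s$ has norm at most $C$ at $x_0$ and at $\gamma^{-1}x_0$. So $d(x_0,\gamma^{-1}x_0)\le L$, and this leaves finitely many $\gamma$.
\end{proof}

We will always take $W=\xg^*$.

\section{Fuchsian holonomy in dimension five}\label{sec3}

Let $G=\xsl(2,\xr)$, let $H$ be the upper half plane with coordinate $z=x+iy$ and curvature $-1$, and let $E=\xr^2$ with $\omega(u,w)=u_1w_2-u_2w_1$. The unit vector $v_0=\partial_y$ at $i$ has $\tau_{v_0}=\mathrm{diag}(\frac12,-\frac12)$. If $v=gv_0$, we say that the image under $g$ of the standard basis of $E$ is \emph{adapted} to $v$. It is unique up to sign. We give $E$ the scalar products $(\ ,\ )_z$ for which adapted bases at $z$ are orthonormal.

\begin{propo}\label{p2}
Let $S$ be a closed orientable hyperbolic surface, and lift its holonomy to a lattice $\Gamma\subset\xsl(2,\xr)$. Then $\Gamma$ acts properly on a $5$-dimensional affine space $V$. The linear part has an invariant subspace $\xg^*\cong\xr^{2+1}$, with quotient $\xr^2$. The manifold $V/\Gamma$ is diffeomorphic to a vector bundle of rank $3$ over $S$.
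\end{propo}

\begin{proof}
By the Riemann--Roch theorem there is a holomorphic function $\phi\ne0$ on $H$ with
$$\phi(\gamma z)=(\gamma_{21}z+\gamma_{22})^3\phi(z)\qquad(\gamma\in\Gamma);$$
these functions are the sections of a line bundle of degree $3g-3$, where $g$ is the genus. Define real $E$-valued forms $a,a'$ by
$$a+ia'=\phi(z)\begin{pmatrix}z\\1\end{pmatrix}dz.$$
They are closed and equivariant. For $u,w\in E$ define $u\cdot w\in\xg^*$ by $(u\cdot w)(\xi)=\omega(\xi u,w)$, and put $b(v)w=a'(v)\cdot w$. Then $b$ is closed and equivariant.

Let $\mathbf n:H\to\xg^*$ be the $G$-equivariant map
$$\mathbf n(z)(\xi)=\frac{\xi_{12}+2x\,\xi_{11}-(x^2+y^2)\,\xi_{21}}{y}.$$
With $\Delta=y^2(\partial_x^2+\partial_y^2)$ we have $\Delta\mathbf n=2\mathbf n$. For a unit vector $v$ we have
\begin{equation}\label{eq1}
\mathbf n(\tau_v)=0,\qquad (*d\mathbf n)(v)(\tau_v)=1,
\end{equation}
as one checks at $v_0$, using $*dx=dy$.

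Write $\phi(i)=\alpha+i\beta$. At the point $i$,
$$a(\partial_x)=a'(\partial_y)=(-\beta,\alpha),\qquad a'(\partial_x)=-a(\partial_y)=(\alpha,\beta).$$
The group $G$ permutes the holomorphic forms $\phi(z)\binom z1dz$ on $H$, so we can draw two conclusions which hold at every point. First, in a basis adapted to $v$,
\begin{equation}\label{eq2}
a(v)=(a_1,a_2)\quad\Longrightarrow\quad a'(v)=(a_2,-a_1).
\end{equation}
Second, an orthonormal basis $e_1,e_2$ has $e_1\cdot e_1+e_2\cdot e_2=\mathbf n$, and therefore
$$b\wedge a=-y^3|\phi|^2\,\mathbf n\,dA.$$

The function $y^3|\phi|^2$ descends to $S$. Let $f$ be the function on $S$ with $2f-\Delta f=y^3|\phi|^2$. By the strong maximum principle $f\ge f_0$ for some constant $f_0>0$. Put
$$c=\mathbf n*df-f*d\mathbf n.$$
Then $dc=(\mathbf n\Delta f-f\Delta\mathbf n)\,dA=b\wedge a$, so $(a,b,c)$ is a system. Its space $V$ of solutions has dimension $2+3$. Differences of solutions satisfy $dw=0$ and $dZ=b(w)$, which gives the description of the linear part. By \eqref{eq1}, $c(v)(\tau_v)=-f$ for every unit vector $v$.

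Given a solution $s=(w,Z)$, define a $1$-form on $H$ by
$$\Psi_s(v)=Z(\tau_v)+\tfrac12(\tau_vw,w).$$
Follow a unit speed geodesic, with velocity $v$ and transvection $\tau$, and use the adapted bases along it. These are the images of the initial one under $e^{t\tau}$. The equation $dw=a$ becomes
$$\dot w_1+\tfrac12w_1=a_1,\qquad \dot w_2-\tfrac12w_2=a_2.$$
By \eqref{eq2},
$$\frac d{dt}Z(\tau)=\tfrac12(a_2w_2-a_1w_1)-f
=\tfrac14\frac d{dt}(w_2^2-w_1^2)-\tfrac14|w|^2-f.$$
Since $(\tau w,w)=\frac12(w_1^2-w_2^2)$, we obtain
\begin{equation}\label{eq3}
\frac d{dt}\Psi_s(v)=-f-\tfrac14|w|^2\le-f_0.
\end{equation}
If $s$ has norm at most $C$ at both ends of a segment, then $\Psi_s(v)$ is bounded there in terms of $C$. By \eqref{eq3}, so is the length of the segment. Proposition~\ref{p1} shows that the action is proper.

By \eqref{eq3} the vector field dual to $\Psi_s$ points inward along large circles, so it has a zero. The same inequality shows that the zero is unique and nondegenerate. Hence $V$ is equivariantly diffeomorphic to $\{(z,s):\Psi_s|_z=0\}$. For fixed $z$, such an $s$ is freely determined by $w(z)$ and the restriction of $Z(z)$ to the Lie algebra of the stabilizer of $z$. So $V/\Gamma$ is the sum of the bundle $(H\times E)/\Gamma$ and a trivial line bundle.
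\end{proof}

\section{Arithmetic lattices}\label{sec4}

Now let $G=\xso(n,1)_0$ or $\xsu(n,1)$ with $n\ge2$. Let $E=\xr^{n+1}$ or $\xc^{n+1}$, with its form $\langle\ ,\ \rangle$ of signature $(n,1)$, linear in the first variable. We regard $E$ as a real $G$-module. We represent a point of $H$ by a vector $x$ with $\langle x,x\rangle=-1$, and tangent vectors by elements of $x^\perp$. Then
$$\tau_vw=\langle w,v\rangle x-\langle w,x\rangle v.$$

For $u,w\in E$ define $u\wedge w\in\xg^*$ by $(u\wedge w)(\xi)=\re\langle\xi u,w\rangle$. This product is antisymmetric and $G$-equivariant. To a closed $E$-valued $1$-form $a$ we attach the closed $\xg^*$-valued $2$-form
$$\Omega_a(u,v)=2\,a(u)\wedge a(v).$$
Thus $\Omega_a=b\wedge a$, where $b(v)w=a(v)\wedge w$. For any $\xg^*$-valued $2$-form $\Omega$ we define a function
$$T(\Omega)=\sum_{i,j}\Omega(e_i,e_j)\big([\tau_i,\tau_j]\big),$$
where $e_i$ is a real orthonormal basis of $T_xH$ and $\tau_i=\tau_{e_i}$.

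We use two standard facts. The first is the theorem of Matsushima and Murakami \cite{MM}. If $\Gamma$ is a torsion free cocompact lattice, each class in $H^1(\Gamma,E)$ is represented by a unique equivariant harmonic form $a$, and at every point this form satisfies
\begin{equation}\label{eq4}
\tau_ua(v)=\tau_va(u),\qquad\sum_i\tau_i\,a(e_i)=0.
\end{equation}
The second is the vanishing of the relative Lie algebra cohomology of $G$ with coefficients in a nontrivial irreducible finite dimensional module \cite[Chapter II]{BW}. It implies that each closed $G$-invariant $\xg^*$-valued $2$-form on $H$ is the differential of a $G$-invariant $1$-form.

\begin{lemma}\label{l1}
Let $a$ be an equivariant harmonic form, and let $\|a\|$ be its supremum norm.

a) $\langle a(v),x\rangle=0$ for all $v\in T_xH$, and $T(\Omega_a)>0$ wherever $a\ne0$.

b) Suppose $dw=a$. Along a unit speed geodesic $x(t)$, $0\le t\le L$, with velocity $v$ and transvection $\tau$, put $p=\langle w,x\rangle$ and $q=\langle w,v\rangle$. Then
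\begin{gather}
(a(v)\wedge w)(\tau)=\frac d{dt}\re(q\bar p)-|p|^2-|q|^2,\label{eq5}\\
\int_0^L(|p|^2+|q|^2)\,dt\le2\|a\|^2L+|(p-q)(0)|^2+|(p+q)(L)|^2.\label{eq6}
\end{gather}
\end{lemma}

\begin{proof}
a) The component of the first equation of \eqref{eq4} in $x^\perp$ reads $\langle a(v),x\rangle u=\langle a(u),x\rangle v$. Since $n\ge2$, we can take $u$ linearly independent of $v$ over the field of scalars. So $\langle a(v),x\rangle=0$, and $\tau_ua(v)=\langle a(v),u\rangle x$. Write $a_i=a(e_i)$. The $\tau_i$ are skew for $\langle\ ,\ \rangle$, so \eqref{eq4} gives
$$T(\Omega_a)=2\re\sum_{i,j}\big(\langle\tau_ia_i,\tau_ja_j\rangle-\langle\tau_ja_i,\tau_ia_j\rangle\big)=2\sum_{i,j}|\langle a_i,e_j\rangle|^2.$$

b) Put $\beta=\langle a(v),v\rangle$. Since $\dot x=v$ and $\dot v=x$, we have $\dot p=q$ and $\dot q=p+\beta$. Also $(a(v)\wedge w)(\tau)=\re\langle\beta x,w\rangle=\re(\beta\bar p)$, and \eqref{eq5} follows. Next,
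$$\frac d{dt}(p+q)=(p+q)+\beta,\qquad\frac d{dt}(p-q)=-(p-q)-\beta.$$
Integrate the first equation backward from $L$ and the second forward from $0$. This gives
$$|p+q|\le e^{t-L}|(p+q)(L)|+\|a\|,\qquad|p-q|\le e^{-t}|(p-q)(0)|+\|a\|.$$
As $|p|^2+|q|^2=\frac12(|p+q|^2+|p-q|^2)$, we obtain \eqref{eq6}.
\end{proof}

\begin{lemma}\label{l2}
Let $\Omega$ be a closed $G$-invariant $\xg^*$-valued $2$-form with $T(\Omega)>0$. Then $\Omega=dc$, where $c$ is $G$-invariant and $c(v)(\tau_v)$ is a negative constant on unit vectors $v$.
\end{lemma}

\begin{proof}
Take any invariant primitive $c$. Since $G$ is transitive on unit vectors, $c(v)(\tau_v)$ is a constant $\kappa$. For an invariant form,
$$dc(u,v)(\xi)=c(u)([\tau_v,\xi])-c(v)([\tau_u,\xi]).$$
We have $\sum_j[\tau_j,[\tau_j,\tau_v]]=r\tau_v$, where $-r<0$ is the Einstein constant of $H$. Hence
$$T(dc)=-2\sum_{i,j}c(e_i)\big([\tau_j,[\tau_j,\tau_i]]\big)=-2r\kappa\dim H,$$
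and $\kappa<0$.
\end{proof}

\begin{propo}\label{p3}
Let $\Gamma$ be a cocompact arithmetic lattice in $\xso(n,1)_0$ or $\xsu(n,1)$, $n\ge2$. Suppose that $H^1(\Gamma',E)\ne0$ for some subgroup $\Gamma'$ of finite index. Then $\Gamma$ acts properly on a finite dimensional affine space.
\end{propo}

\begin{proof}
If a finite index subgroup $\Gamma_1$ acts properly on $V$, then $\Gamma$ acts by right translation on the affine space of $\Gamma_1$-equivariant maps $\Gamma\to V$. Evaluation at the identity is $\Gamma_1$-equivariant, so this action is proper. Also, restriction to a finite index subgroup is injective on $H^1$. So we may assume that $\Gamma$ is torsion free and $H^1(\Gamma,E)\ne0$, and it suffices to find a proper action of a finite index subgroup.

The commensurator $\Lambda$ of $\Gamma$ is dense in $G$ \cite[\S6.2]{Zi}; this is our only use of arithmeticity. Let $\mathcal H$ be the set of harmonic $E$-valued $1$-forms on $H$ which are equivariant under some finite index subgroup of $\Gamma$. It is preserved by $\Lambda$. Let $\mathcal S$ be the vector space of those finite real linear combinations of the forms $\Omega_a$, $a\in\mathcal H$, which are equivariant under $\Gamma$ itself.

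\begin{lemma}\label{l3}
There are forms $\Omega_j\in\mathcal S$, each a combination of forms $\Omega_a$ with positive coefficients, which converge in $C^\infty$ to a closed $G$-invariant form $\Omega_\infty$ with $T(\Omega_\infty)>0$.
\end{lemma}

\begin{proof}
Fix a base point $x_0$. Given a $\xg^*$-valued $2$-form $\Omega$ on $H$, translate its value at $gx_0$ back to $x_0$ by $g^{-1}$. This identifies $\Omega$ with a function on $G$ with values in $\xhom(\bigwedge^2T_{x_0}H,\xg^*)$. Equivariance under a subgroup becomes left invariance under it, and the $G$-invariant forms become constant functions.

Let $\mathcal L$ be the completion of the union of the spaces $L^2(\Gamma_1\backslash G)$ of such functions. Here $\Gamma_1$ runs over the finite index subgroups of $\Gamma$, and each quotient has total measure $1$. The group $\Lambda$ acts unitarily on $\mathcal L$ by left translation. On $L^2(\Gamma_1\backslash G)$, the orthogonal projection $P$ onto $L^2(\Gamma\backslash G)$ is an average of finitely many translations by elements of $\Gamma$. By approximation, $P$ fixes every $\Gamma$-fixed vector of $\mathcal L$.

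Take a nonzero $\Gamma$-equivariant harmonic form $a$. The closed convex hull of the orbit $\Lambda\cdot\Omega_a$ has a unique element $\Omega_\infty$ of least norm, which is therefore fixed by $\Lambda$. In particular it lies in $L^2(\Gamma\backslash G)$. It is thus a locally square integrable function on $G$ invariant under a dense subgroup, so it is constant.

Choose convex combinations of translates $\lambda\cdot\Omega_a=\Omega_{\lambda\cdot a}$ converging to $\Omega_\infty$, and let $\Omega_j$ be their images under $P$. These are again convex combinations of translates, they lie in $\mathcal S$, and they converge to $\Omega_\infty$ in $L^2(\Gamma\backslash G)$. Left translation and convex combination do not increase the supremum norm of any left invariant derivative. By the Arzel\`a--Ascoli theorem the convergence is in $C^\infty$, so $\Omega_\infty$ is closed. These operations also preserve the mean value of $T$, which is positive for $\Omega_a$ by lemma~\ref{l1}.
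\end{proof}

By lemma~\ref{l2}, $\Omega_\infty=dc_\infty$ with $c_\infty(v)(\tau_v)=\kappa<0$ on unit vectors. So the classes of the $\Omega_j$ tend to $0$ in the finite dimensional space $H^2(\Gamma,\xg^*)$. Choose $\Theta_1,\dots,\Theta_r\in\mathcal S$ whose classes form a basis of the image of $\mathcal S$ in this space. There are numbers $\epsilon_{jl}$, tending to $0$ as $j\to\infty$, such that
$$\Omega'_j=\Omega_j+\sum_l\epsilon_{jl}\Theta_l$$
is exact on $\Gamma\backslash H$. The exact forms $\Omega'_j-\Omega_\infty$ tend to $0$ in $C^\infty$. Applying the Green operator of the compact manifold $\Gamma\backslash H$, we find equivariant $1$-forms $c_j$ with $dc_j=\Omega'_j$ and $c_j\to c_\infty$ uniformly.

Write each $\Theta_l$, once and for all, as a combination of forms $\Omega_a$. Then
$$\Omega'_j=\sum_{i=1}^m\mu_i\Omega_{a_i},\qquad a_i\in\mathcal H.$$
The negative coefficients come only from the $\Theta_l$. They multiply forms from a fixed finite list, and they tend to $0$ as $j\to\infty$. So we can fix $j$ such that, with $c=c_j$,
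\begin{equation}\label{eq7}
c(v)(\tau_v)\le\frac\kappa2\quad\text{for }|v|=1,\qquad
2\sum_{\mu_i<0}|\mu_i|\,\|a_i\|^2\le\frac{|\kappa|}4.
\end{equation}

Let $\Gamma_1$ be a finite index subgroup under which all the $a_i$ are equivariant. Since $dc=\sum\mu_i\Omega_{a_i}$, the equations
$$dw_i=a_i\quad(1\le i\le m),\qquad dZ=\sum_i\mu_i\,a_i\wedge w_i+c$$
come from a system for $\Gamma_1$, with modules $E^m$ and $\xg^*$. Take a solution, and a unit speed geodesic segment of length $L$ at both ends of which the solution has norm at most $C$. Define $p_i,q_i$ as in lemma~\ref{l1}, and put
$$\Psi=Z(\tau)-\sum_i\mu_i\re(q_i\bar p_i).$$
By \eqref{eq5},
$$\dot\Psi=c(v)(\tau)-\sum_i\mu_i(|p_i|^2+|q_i|^2).$$
Discard the terms with $\mu_i>0$, and estimate the others by \eqref{eq6}. By \eqref{eq7},
$$\Psi(L)-\Psi(0)\le\frac\kappa4L+C',$$
where $C'$ depends only on $C$ and the system. The values $\Psi(0)$ and $\Psi(L)$ are also bounded in terms of $C$. Since $\kappa<0$, the length $L$ is bounded, and proposition~\ref{p1} shows that $\Gamma_1$ acts properly.
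\end{proof}

We recall the lattices of the first type. Let $k\ne\xq$ be a totally real number field and $k'$ a totally imaginary quadratic extension. Let $h$ be a hermitian form in $n+1$ variables over $k'$, of signature $(n,1)$ at one real place of $k$ and definite at the others. A cocompact lattice in $\xsu(n,1)$ is \emph{of the first type} if it is commensurable with the group of integral points of $\xsu(h)$ for such an $h$.

\begin{corollary}\label{c1}
Every cocompact arithmetic lattice of the first type in $\xsu(n,1)$, $n\ge2$, acts properly on a finite dimensional affine space. In particular every closed complex hyperbolic manifold of the first type is homotopy equivalent to a complete affine manifold.
\end{corollary}

\begin{proof}
For each $l\ge0$, a lattice of the first type has a finite index subgroup $\Gamma'$ with $H^1(\Gamma',\mathrm{Sym}^l\xc^{n+1})\ne0$. This is Kazhdan's theorem \cite{Ka}, extended to nontrivial coefficients by Borel and Wallach \cite[Chapter VIII, \S5]{BW}; see also \cite{Li}. Take $l=1$ and apply proposition~\ref{p3}. The fundamental group of the manifold has a finite index subgroup which lifts to $\xsu(n,1)$, so it acts properly by the first paragraph of that proof. Both the manifold and the affine quotient are aspherical.
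\end{proof}

The corollary passes to subgroups. For example, the arithmetic lattices in $\xso(n,1)$ defined by skew-hermitian forms over a quaternion algebra with center $k\ne\xq$ are virtually contained in lattices of the first type; see \cite{RV}. So they too act properly. The actions can also be made isometric. If $\Gamma$ acts properly on $V$, it acts properly on $T^*V$, where it preserves a flat metric of neutral signature.

\section{The case of dimension four}\label{sec5}

\begin{propo}\label{p4}
No surface group acts properly on an affine space of dimension at most $4$.
\end{propo}

\begin{proof}
Adding trivial factors, we may suppose that a surface group $\Gamma$ acts properly on an affine space $A$ whose vector space $U$ has dimension $4$. Then $\Gamma$ acts freely and is discrete in the affine group. Passing to a finite index subgroup, we assume that its Zariski closure is Zariski connected.

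An affine map with no fixed point has $1$ as an eigenvalue. So the polynomial $\det(\gamma-1)$ vanishes on the Zariski closure. By connectedness it vanishes identically on one composition factor of $U$, and this factor has a zero weight over $\xc$. An irreducible real representation of dimension $2$ or $4$ of a connected reductive group has no zero weight. So the composition factors have dimensions $(3,1)$, $(2,1,1)$ or $(1,1,1,1)$.

The Zariski closure contains a discrete free group, so it is not amenable. Hence there are invariant subspaces $W\subset W'$ such that its derived group acts on $W'/W$ as $\xsl(2,\xr)$, $\xsl(3,\xr)$ or $\xso(2,1)$, and all other composition factors are lines. The actions of $\Gamma$ on $W$ and on $A/W'$ are solvable. Let $N\subset[\Gamma,\Gamma]$ be a term of the derived series of $\Gamma$ which acts trivially on both. Then $N$ is normal in $\Gamma$, commutes with the translations in $W$, and acts on $W'/W$ as a Zariski dense subgroup of the simple group just named.

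\smallskip
\emph{The groups $\xsl(2,\xr)$ and $\xsl(3,\xr)$.} Let $A'$ be an affine subspace parallel to $W'$. It is preserved by $N$. The elements of $N$ with real eigenvalues of distinct moduli on $W'/W$ are Zariski dense \cite{Pr}, so some $\gamma\in N$ has no eigenvalue of modulus $1$ there. Inverting $\gamma$ if necessary, we assume that its contracting subspace has at least half the dimension of $W'/W$.

The element $\gamma$ fixes one point of $A'/W$, and acts on the fiber over it as translation by some $t\in W$. If $y\in A'$ projects into the stable subspace of this fixed point, then $\gamma^ky-kt$ converges as $k\to\infty$. The same is true, with the same $t$, for any conjugate $\gamma'=g\gamma g^{-1}$ with $g\in N$. Choose $g$ so that the contracting subspaces of $\gamma$ and $\gamma'$ span $W'/W$. Then the two stable subspaces meet, and there is a point $y$ for which both $\gamma^ky-kt$ and $\gamma'^ky-kt$ converge. The elements $\gamma^k\gamma'^{-k}$ carry the second sequence to the first. They are distinct, because the contracting subspaces of $\gamma$ and $\gamma'$ differ. This contradicts properness.

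\smallskip
\emph{The group $\xso(2,1)$.} We first arrange that $W$ is a line. Otherwise $W=0$, and the linear part of $N$ lies in $\xso(2,1)\ltimes\xr^{2+1}$, acting trivially on $U/W'$. An element $\gamma\in N$ displaces every point by a vector in $W'$. If the linear map $\gamma-1$ had rank $3$, then $\gamma$ would have a fixed point. So the rank is at most $2$ on the Zariski closure of the linear part of $N$. This closure therefore does not contain $\xr^{2+1}$. By irreducibility it meets $\xr^{2+1}$ trivially, so it is semisimple and fixes a unique line in $U$. Since $N$ is normal, $\Gamma$ preserves this line, and we take it as $W$.

Now $\Gamma$ acts on $\bar A=A/W\cong\xr^{2+1}$ by Lorentzian similarities, and $N$ acts by isometries. Let $B_R$ be the Euclidean ball of radius $R$ in $\bar A$. Call a sequence of distinct elements $\delta_k\in\Gamma$ \emph{wide} if there are null affine planes $\Pi_k$, converging to a plane $\Pi$, such that for every $R$ some compact set $K\subset\bar A$ satisfies
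$$\delta_kK\supset\Pi_k\cap B_R\quad\text{for all }k.$$
An element of $\xso(2,1)$ carries the unit ball to an ellipsoid which contains the unit disc of some null plane. So a subgroup which acts on $\bar A$ by isometries, and not properly, contains a wide sequence.

\begin{lemma}\label{l4}
The group $N$ contains a wide sequence.
\end{lemma}

\begin{proof}
First we find one in $\Gamma$. If $\Gamma$ acts on $\bar A$ by isometries, the action is not proper by Mess's theorem \cite[Proposition 25]{Me}. Otherwise some $h_0\in\Gamma$ has similarity ratio $\chi>1$. Choose a hyperbolic element $\gamma\in N$ whose attracting null direction is not carried by $h_0$ to its repelling one. For large $m$, the eigenvalues of $h=h_0\gamma^m$ have moduli $\chi\lambda>\chi>1>\chi/\lambda$. So $h$ has a fixed point, and expands the null plane through it spanned by the first two eigenvectors. The powers of $h$ are wide.

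Let $\delta_k\in\Gamma$ be wide, and let $\xi$ be a null vector parallel to $\Pi$. If $g\in N$ moves the direction of $\xi$, the lines $\Pi_k\cap g^{-1}\Pi_k$ converge, so they contain a bounded sequence $y_k$. Both $y_k$ and $gy_k$ lie in $\delta_kK$ for a suitable compact $K$. Thus $\delta_k^{-1}g\delta_k\,K$ meets $K$. Two noncommuting elements $g,g'$ of a surface group have trivial common centralizer, and so
\begin{equation}\label{eq8}
\text{one of the sequences }\delta_k^{-1}g\delta_k,\ \delta_k^{-1}g'\delta_k\text{ takes infinitely many values.}
\end{equation}
By Zariski density there are two noncommuting choices of $g$. So $N$ does not act properly on $\bar A$.
\end{proof}

We repeat the second half of this argument in $A$. Let $\delta_k\in N$ be wide, with $\Pi_k,\Pi,\xi$ as before. Write $A=\bar A\times\xr$, so that $g\in N$ acts by $(y,s)\mapsto(gy,s+\ell_g(y))$ with $\ell_g$ affine. The image of $\bar A\times\{0\}$ under $\delta_k$ is the graph of an affine function; let $\sigma_k$ be its restriction to $\Pi_k$. For every $R$ there is a compact set $K\subset A$ with
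$$\delta_kK\supset\{(y,s):y\in\Pi_k\cap B_R,\ |s-\sigma_k(y)|\le R\}\quad\text{for all }k.$$
For $g\in N$ moving the direction of $\xi$, consider on the line $\Pi_k\cap g^{-1}\Pi_k$ the affine function
$$F_k(y)=\sigma_k(gy)-\sigma_k(y)-\ell_g(y).$$
Suppose there are points $y_k$ on these lines such that $y_k$ and $F_k(y_k)$ are bounded. Then, for a suitable $K$, both $(y_k,\sigma_k(y_k))$ and its image under $g$ lie in $\delta_kK$. So $\delta_k^{-1}g\delta_k\,K$ meets $K$. By \eqref{eq8}, we will contradict properness if we find two noncommuting elements $g$ with this property.

Let $m_k$ be the norm of the differential $d\sigma_k$. If $m_k$ is bounded along a subsequence, any $g$ as above and any bounded $y_k$ will do. Otherwise we may assume that $m_k\to\infty$, and that $d\sigma_k/m_k$ converges to a linear form $\sigma\ne0$ on $\xi^\perp$. For $g\in\xso(2,1)$ let $\nu=\xi\times g^{-1}\xi$, the Lorentzian cross product. When it is nonzero it spans $\xi^\perp\cap g^{-1}\xi^\perp$. The condition
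$$\sigma(g\nu-\nu)\ne0$$
is Zariski open. It is satisfied by some $g$: a half turn exchanging the direction of $\xi$ with another null direction has $g\nu=-\nu$, and the vectors $\nu$ so obtained span $\xi^\perp$. So the condition holds for two noncommuting elements of $N$. For each of them $F_k/m_k$ is bounded on bounded sets, and its slope is bounded away from $0$. The zeros of the $F_k$ are therefore bounded, and we take them as the $y_k$. This is the required contradiction.
\end{proof}

\begin{corollary}\label{c2}
A surface group acts properly on $\xr^N$ by affine transformations if and only if $N\ge5$.
\end{corollary}

Several questions remain. What is the least dimension in which a given lattice of corollary~\ref{c1} acts properly? In proposition~\ref{p2} the maximum principle did the work that the commensurator does in proposition~\ref{p3}; is there a substitute for the nonarithmetic lattices in $\xsu(2,1)$? And can the quotients in proposition~\ref{p3} be chosen to be vector bundles over the locally symmetric manifold, as they are for surfaces?

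\begin{thebibliography}{99}

\bibitem{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, second edition, Amer. Math. Soc., 2000.

\bibitem{DGK1} J. Danciger, F. Gu\'eritaud and F. Kassel, Geometry and topology of complete Lorentz spacetimes of constant curvature, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016).

\bibitem{DGK2} J. Danciger, F. Gu\'eritaud and F. Kassel, Proper affine actions for right-angled Coxeter groups, \emph{Duke Math. J.} 169 (2020).

\bibitem{DZ} J. Danciger and T. Zhang, Affine actions with Hitchin linear part, \emph{Geom. Funct. Anal.} 29 (2019).

\bibitem{DT} B. Deroin and N. Tholozan, Dominating surface group representations by Fuchsian ones, \emph{Int. Math. Res. Not.} (2016).

\bibitem{FG} D. Fried and W. Goldman, Three-dimensional affine crystallographic groups, \emph{Adv. Math.} 47 (1983).

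\bibitem{GLM} W. Goldman, F. Labourie and G. Margulis, Proper affine actions and geodesic flows of hyperbolic surfaces, \emph{Ann. of Math.} 170 (2009).

\bibitem{GMa} W. Goldman and G. Margulis, Flat Lorentz 3-manifolds and cocompact Fuchsian groups, \emph{Contemp. Math.} 262 (2000).

\bibitem{GMi} W. Goldman and J. Millson, Local rigidity of discrete groups acting on complex hyperbolic space, \emph{Invent. Math.} 88 (1987).

\bibitem{Ka} D. Kazhdan, Some applications of the Weil representation, \emph{J. Analyse Math.} 32 (1977).

\bibitem{La1} F. Labourie, Fuchsian affine actions of surface groups, \emph{J. Differential Geom.} 59 (2001).

\bibitem{La2} F. Labourie, Entropy and affine actions for surface groups, \emph{J. Topol.} 15 (2022).

\bibitem{Li} J.-S. Li, Nonvanishing theorems for the cohomology of certain arithmetic quotients, \emph{J. Reine Angew. Math.} 428 (1992).

\bibitem{Ma} G. Margulis, Free properly discontinuous groups of affine transformations, \emph{Dokl. Akad. Nauk SSSR} 272 (1983).

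\bibitem{MM} Y. Matsushima and S. Murakami, On vector bundle valued harmonic forms and automorphic forms on symmetric Riemannian manifolds, \emph{Ann. of Math.} 78 (1963).

\bibitem{Me} G. Mess, Lorentz spacetimes of constant curvature, \emph{Geom. Dedicata} 126 (2007).

\bibitem{Mi} J. Milnor, On fundamental groups of complete affinely flat manifolds, \emph{Adv. Math.} 25 (1977).

\bibitem{Pr} G. Prasad, $\xr$-regular elements in Zariski-dense subgroups, \emph{Quart. J. Math. Oxford} 45 (1994).

\bibitem{Py} P. Py, Coxeter groups and K\"ahler groups, \emph{Math. Proc. Cambridge Philos. Soc.} 155 (2013).

\bibitem{RV} M. S. Raghunathan and T. N. Venkataramana, The first Betti number of arithmetic groups and the congruence subgroup problem, \emph{Contemp. Math.} 153 (1993).

\bibitem{Wo} M. Wolf, The Weil--Petersson Hessian of length on Teichm\"uller space, \emph{J. Differential Geom.} 91 (2012).

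\bibitem{Zi} R. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
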